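\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\stab}{Stab}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Group actions, girth, and expansion]{Group actions, girth, and expansion in finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite simple group of Lie type of bounded rank. We show that an almost invariant set in any action of $G$ can be exchanged, at polynomial cost, for an almost invariant subset of $G$ itself, unless the acting elements concentrate on a coset of a proper subgroup.

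This has three consequences. Connected Cayley graphs of $G$ with bounded degree and logarithmic girth are expanders, which extends a theorem of Bourgain and Gamburd from $PSL_2(\F_p)$ to all such groups. For generating sets of bounded size, a spectral gap in \emph{one} non-trivial irreducible representation forces a comparable gap in \emph{all} of them. Finally, the exponential losses in the Bourgain--Gamburd method, in Bourgain's incidence theorem for hyperbolas, and in the inverse theorem for symmetry sets in these groups can be replaced by polynomial ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{BG}, Bourgain and Gamburd proved that Cayley graphs of $SL_2(\F_p)$ of bounded degree are expanders once their girth is proportional to $\log p$. Their argument has two stages. First, the random walk is shown to spend little time in any proper subgroup. Then the Balog--Szemer\'edi--Gowers theorem and Helfgott's product theorem \cite{Helfgott} are applied repeatedly to spread the walk over the group. Bourgain \cite{Bourgain} used the second stage to bound incidences with modular hyperbolas.

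Murphy \cite{Murphy} placed such results in a general theory of group actions. Suppose that $G$ acts on $X$, with $A\subseteq G$ and $Y\subseteq X$. He asks what can be said when the \emph{image set} $A(Y)$ is small, or when $A$ lies in the \emph{symmetry set}
\[
\sym_\alpha(Y)=\{g\in G\colon |Y\cap gY|\geq\alpha|Y|\}.
\]
In the cases he treats, a proportion $(\alpha/2)^{O(2^J)}|Y|^{-O(1/J)}$ of $A$ lies in a coset of a proper subgroup, where $J\geq1$ is a free parameter.

These arguments share two limitations. Non-concentration on subgroups has to be supplied from outside, and girth was known to supply it only when the subgroups are very restricted. Moreover, the non-concentration estimate does not improve as the walk spreads, which is the source of the exponent $2^J$. This paper removes both limitations for finite simple groups of bounded rank.

\subsection*{Overview of the results and methods}

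Throughout, $G$ is a finite simple group of Lie type of rank at most $r$, over any finite field. The positive constants $c$ and $C$, and all implied constants, depend only on $r$. For a probability measure $\mu$ on $G$, put
\[
\|\mu\|=\max_{\pi\neq1}\|\pi(\mu)\|,\qquad \beta(\mu)=\max_{g\in G,\ H\lneq G}\mu(gH),
\]
where $\pi$ runs over the non-trivial irreducible unitary representations. We call $1-\|\mu\|$ the \emph{spectral gap}. The uniform measure on a set $S$ is $\mu_S$.

\begin{thm}[Girth implies expansion]\label{thm:girth}
Let $S\subseteq G\setminus\{1\}$ be a symmetric generating set with $d\geq3$ elements, whose Cayley graph has girth $\ell$. Then
\[
1-\|\mu_S\|\geq\frac cd\left(\frac{\ell}{\log|G|}\right)^C.
\]
\end{thm}

The second result determines the spectral gap, up to a constant factor, from any single representation.

\begin{thm}[One representation controls all]\label{thm:one}
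For every probability measure $\mu$ on $G$ and every non-trivial irreducible representation $\pi$,
\[
\|\mu\|\leq\max\{\|\pi(\mu)\|,\beta(\mu)\}^c.
\]
Moreover, $1-\|\mu\|\asymp\min\{1-\|\pi(\mu)\|,\,1-\beta(\mu)\}$.
\end{thm}

A symmetric generating set has $\beta(\mu_S)\leq1-1/|S|$. So for bounded $|S|$, if one Schreier graph of $(G,S)$ with more than one vertex has a gap, then the Cayley graph has a comparable gap.

The third result gives polynomial bounds in the inverse problem.

\begin{thm}[Polynomial bounds]\label{thm:poly}
Let $\mu$ be a probability measure on $G$.
\begin{enumerate}
\item If $\beta(\mu)\leq|G|^{-\epsilon}$ with $\epsilon>0$, then $\|\mu\|\leq|G|^{-c\epsilon^C}$.
\item Let $G$ act transitively on $X$, let $Y\subseteq X$ be non-empty, and let $2|Y|/|X|\leq\alpha\leq1$. If $\sum_g\mu(g)|Y\cap gY|\geq\alpha|Y|$, then for all $J\geq1$,
\[
\beta(\mu)\geq(\alpha/2)^{CJ^C}|Y|^{-1/J}.
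\]
\end{enumerate}
\end{thm}

Part (2) applies to $\mu=\mu_A$ whenever $A\subseteq\sym_\alpha(Y)$. It also covers small image sets, because $|A(Y)|\leq K|Y|$ implies $A\subseteq\sym_{1/(K+1)}(Y\cup A(Y))$. The usual iteration proves (1) with a saving exponentially small in $1/\epsilon$, which gives a uniform gap for $\epsilon\geq C/\log\log|G|$. Part (1) gives a uniform gap for $\epsilon\geq(\log|G|)^{-c}$.

All three theorems come from a criterion that involves only the probability of returning to the identity. Write $\check\mu(g)=\mu(g^{-1})$ and $\nu=\check\mu*\mu$, and let $\nu^n$ be the $n$-fold convolution of $\nu$.

\begin{thm}[Expansion from returns]\label{thm:main}
If $\nu^n(1)\leq e^{-a}$ and $\beta(\mu)^n\leq e^{-a}$ for some $n\geq1$ and $a>0$, then
\[
-\log\|\mu\|\geq c\,\frac an\left(\frac a{\log|G|}\right)^C.
\]
\end{thm}

The new ingredient is that, up to a power, a subgroup attracts the walk no more than the identity does.

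\begin{thm}[Subgroups versus points]\label{thm:subgroups}
For every proper subgroup $H$, every $g\in G$ and every $n\geq1$,
\[
\nu^n(gH)\leq C\max\{\nu^{2n}(1),\,\beta(\mu)^n\}^c.
\]
\end{thm}

To prove this, we note that frequent returns to $H$ produce a small almost invariant set $Y\subseteq G/H$. The set $Y\times Y$ is almost invariant too. Pairs of points with equal stabilizers cannot account for this invariance, since otherwise $\mu$ would concentrate on a coset of a normalizer. Discarding these pairs makes the stabilizers smaller. After boundedly many rounds the action is free, and a small almost invariant subset of $G$ forces frequent returns to $1$.

Theorem~\ref{thm:subgroups} holds at all times $n$. The non-concentration estimate therefore improves as the walk spreads, and each doubling of $n$ increases $-\log\nu^n(1)$ by a fixed \emph{factor}.

We do not prove that $\|\mu\|\leq\beta(\mu)^c$ for all $\mu$. That bound would imply the conjecture that all Cayley graphs of these groups of bounded degree are uniform expanders \cite{BreuillardICM}.

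\subsection*{Related work}

For $PSL_2(\F_p)$, the qualitative form of Theorem~\ref{thm:girth} is in \cite{BG}, and Kowalski \cite{Kowalski} made the method explicit, with exponential losses. There girth controls subgroups because they are solvable or of bounded order. In higher rank, or over extension fields, proper subgroups can have large girth themselves. Breuillard, Green, Guralnick and Tao \cite{BGGT} overcame this for \emph{random} generators, using strongly dense free subgroups. To our knowledge, Theorems~\ref{thm:girth} and~\ref{thm:one} are new for general $G$, even qualitatively.

Becker and Breuillard proved uniform anti-concentration estimates in infinite linear groups \cite{BB1}, and deduced uniform expansion outside a density zero set of characteristics \cite{BB2}. Our results have no exceptional primes. Jing and Zou \cite{JZ} extended Bourgain's incidence theorem to linear groups over all fields, with exponential dependence on the parameters.

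Section~\ref{sec:growth} follows the flattening scheme of \cite{BG} and ends with the multiplicity argument of Sarnak and Xue \cite{SX}. Lemma~\ref{lem:nash} is a form of the truncation used to study spectral profiles \cite{GMT}. Passing to tuples to obtain a free action appears in \cite{Murphy,JZ}, where hypotheses on $Y$ or on the action guarantee that most tuples have trivial stabilizer. Here the reduction is forced by almost invariance itself. Combining invariant means with a chain condition on stabilizers goes back, in a qualitative setting, to Dani \cite{Dani} and Tucker-Drob \cite{TD}.

\subsection*{Organization}
\begin{itemize}
\item Section~\ref{sec:background} collects standard facts.
\item Section~\ref{sec:vectors} transfers almost invariant vectors to the regular action and proves Theorem~\ref{thm:subgroups}.
\item Section~\ref{sec:growth} proves Theorem~\ref{thm:main}.
\item Section~\ref{sec:applications} deduces Theorems~\ref{thm:girth}--\ref{thm:poly}, and treats hyperbolas and groups of integer matrices.
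\end{itemize}

\subsection*{Notation}
We write $u\ll v$ for $u\leq Cv$, and $u\asymp v$ for $u\ll v\ll u$. The constants $c,C$ may change from line to line, while constants with subscripts are fixed. Logarithms are natural. Norms and inner products of functions use counting measure.

\section{Background}\label{sec:background}

\subsection{Random walks}

Fix $\mu$, and put
\[
\beta=\beta(\mu),\qquad b=-\log\beta,\qquad h(n)=-\log\nu^n(1).
\]
We assume $\beta<1$. When $\beta=1$, Theorems~\ref{thm:poly}--\ref{thm:subgroups} and the first part of Theorem~\ref{thm:one} are trivial or vacuous.

If $G$ acts on a finite set $X$, then $G$ acts on $\ell^2(X)$ by $(gf)(x)=f(g^{-1}x)$, and measures act by averaging. As an operator, $\nu=\mu^*\mu$ is self-adjoint with spectrum in $[0,1]$. Hence $h$ is non-decreasing. Also $\nu^n(g)\leq\nu^n(1)$ for all $g$, so $h(n)\leq\log|G|$. Since $\nu$ is an average of left translates of $\mu$, we have
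\begin{equation}\label{eq:coset}
\nu(gH)\leq\beta\quad\text{for all proper subgroups $H$.}
\end{equation}
In particular $b\leq h(1)$. The symmetry of $\nu$ gives, for any subgroup $H$,
\begin{equation}\label{eq:square}
\nu^{2n}(H)=\sum_{gH\in G/H}\nu^n(gH)^2.
\end{equation}
We use the Dirichlet form
\[
\D(f)=\|f\|^2-\ip{\nu f}f=\frac12\sum_g\nu(g)\|gf-f\|^2.
\]

\subsection{Groups of Lie type}

We need four published results.

\begin{fact}[Gill and Liebeck \cite{GL}]\label{fact:base}
There is $m=m(r)$ with the following property. If $G$ acts primitively on a set $\Omega$ with $|\Omega|>1$, and $\omega_1,\dots,\omega_k\in\Omega$ satisfy
\[
G\gneq\stab(\omega_1)\gneq\stab(\omega_1,\omega_2)\gneq\dots\gneq\stab(\omega_1,\dots,\omega_k),
\]
then $k\leq m$. Here the stabilizers are point-wise.
\end{fact}

This is their bound for the length of an irredundant base; any such sequence extends to one.

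\begin{fact}[Product theorem \cite{BGT,PS}]\label{fact:product}
If $A$ generates $G$, then $A^3=G$ or $|A^3|\gg|A|^{1+c}$.
\end{fact}

\begin{fact}[Weighted Balog--Szemer\'edi--Gowers theorem, \cite{Tao}, {\cite[Theorem 2.1]{JZ}}]\label{fact:bsg}
Let $\rho$ be a symmetric probability measure on a finite group, and let $K\geq2$. If $\|\rho*\rho\|_2\geq K^{-1}\|\rho\|_2$, then there are a set $A$ and an element $x$ such that
\[
|A^3|\leq K^C|A|,\qquad |A|\leq K^C\|\rho\|_2^{-2},\qquad \rho(xA)\geq K^{-C}.
\]
\end{fact}

\begin{fact}[Landazuri and Seitz \cite{LS}; Gluck \cite{Gluck}]\label{fact:char}
There is $\kappa=\kappa(r)\in(0,1)$ such that every non-trivial irreducible character $\chi$ of $G$ satisfies $\chi(1)\geq|G|^\kappa$, and $|\chi(g)|\ll|G|^{-\kappa}\chi(1)$ for all $g\neq1$.
\end{fact}

\section{Almost invariant vectors}\label{sec:vectors}

For a non-zero function $f\geq0$ on a finite $G$-set, define its \emph{size} and \emph{loss} by
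\[
z(f)=\log|\supp f|,\qquad \phi(f)=-\log\frac{\ip{\nu f}f}{\|f\|^2}.
\]
For $f=1_Y$ and $\mu=\mu_A$, the quantity $e^{-\phi(f)}$ is Murphy's action energy $E(A,Y)$ divided by $|A|^2|Y|$.

\subsection{Conversions between vectors and returns}

\begin{lem}[Quotients]\label{lem:push}
Let $q\colon X\to X'$ be a map of $G$-sets, and let $f\geq0$ be non-zero on $X$. Then there is $f'\geq0$ on $X'$ with $z(f')\leq z(f)$ and $\phi(f')\leq\phi(f)$.
\end{lem}
\begin{proof}
Let $f'(x')$ be the $\ell^2$ norm of $f$ on $q^{-1}(x')$. Then $\|f'\|=\|f\|$. The Cauchy--Schwarz inequality on each fibre gives $\ip{gf}f\leq\ip{gf'}{f'}$ for all $g$.
\end{proof}

\begin{lem}[From vectors to returns]\label{lem:return}
Let $G$ act on itself by left translation, and let $f\geq0$ be non-zero on $G$. Then $h(n)\leq z(f)+n\phi(f)$ for all $n\geq1$.
\end{lem}
\begin{proof}
Normalize so that $\|f\|=1$. Jensen's inequality for the spectral measure of $f$ gives the first step in
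\[
e^{-n\phi(f)}\leq\ip{\nu^nf}f=\sum_{x,y}\nu^n(yx^{-1})f(x)f(y)\leq\nu^n(1)\|f\|_1^2\leq\nu^n(1)|\supp f|.\qedhere
\]
\end{proof}

\begin{lem}[From returns to vectors]\label{lem:nash}
Let $H\leq G$ and $B=-\log\nu^{2n}(H)$. There is $f\geq0$ on $G/H$ with $z(f)\leq2B+2$ and $\phi(f)\leq B/n$.
\end{lem}
\begin{proof}
Let $\delta$ be the indicator of the point $H\in G/H$, and let $u=\nu^n\delta$. Then $u\geq0$, $\|u\|_1=1$ and $\|u\|^2=e^{-B}$. Jensen's inequality gives
\[
\ip{\nu^{2n+1}\delta}\delta\geq\ip{\nu^{2n}\delta}\delta^{1+1/(2n)},
\]
so $\alpha:=\ip{\nu u}u/\|u\|^2\geq e^{-B/(2n)}$. Put
\[
\tau=\frac{\alpha\|u\|^2}{2(1+\alpha)},\qquad f=\max(u-\tau,0).
\]
Then $|\supp f|\leq1/\tau\leq4e^{2B}$. Since $f^2\geq u^2-2\tau u$ pointwise, we have $\|f\|^2\geq\|u\|^2/(1+\alpha)$. Truncation does not increase differences, so $\D(f)\leq\D(u)=(1-\alpha)\|u\|^2$. Thus $\D(f)\leq(1-\alpha^2)\|f\|^2$, which means that $\phi(f)\leq-2\log\alpha\leq B/n$.
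\end{proof}

\subsection{Shrinking stabilizers}

The next lemma is the main step. It is where the simplicity of $G$ is essential.

\begin{lem}[Squaring]\label{lem:squaring}
Let $X$ be a transitive $G$-set whose point stabilizers are non-trivial and proper. Let $f\geq0$ be non-zero on $X$, with $\phi(f)\leq b/100$. Then there are an orbit $X'\subseteq X\times X$ and a non-zero function $f'\geq0$ on $X'$ such that
\begin{enumerate}
\item $\stab(x,y)\lneq\stab(x)$ for all $(x,y)\in X'$,
\item $z(f')\leq2z(f)$ and $\phi(f')\leq40\phi(f)$.
\end{enumerate}
\end{lem}
\begin{proof}
Normalize so that $\|f\|=1$, and write $\phi=\phi(f)$ and $\alpha=e^{-\phi}$. Partition $X$ into \emph{classes} of points with equal stabilizers. The group $G$ permutes the classes. The stabilizer of the class of $x$ is the normalizer of $\stab(x)$, which is proper because $G$ is simple. By \eqref{eq:coset},
\begin{equation}\label{eq:classes}
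\nu\{g\colon gP=Q\}\leq\beta\quad\text{for all classes $P,Q$.}
\end{equation}
Put $w(P)=\sum_{x\in P}f(x)^2$, so that $\sum_Pw(P)=1$.

Let $F(x,y)=f(x)f(y)$. Write $F=F_0+F_1$, where $F_0$ is the restriction of $F$ to pairs lying in a common class. This set of pairs is $G$-invariant, so
\begin{equation}\label{eq:split}
\ip{\nu F_0}{F_0}+\ip{\nu F_1}{F_1}=\ip{\nu F}F=\sum_g\nu(g)\ip{gf}f^2\geq\alpha^2.
\end{equation}
We claim that $F_1\neq0$ and $\phi(F_1)\leq40\phi$.

Suppose first that $\phi\geq1/40$. By Cauchy--Schwarz on each class,
\[
\ip{gF_0}{F_0}=\sum_P\Bigl(\sum_{x\in P}f(g^{-1}x)f(x)\Bigr)^2\leq\sum_Pw(g^{-1}P)w(P).
\]
Averaging over $g$ and using \eqref{eq:classes} gives $\ip{\nu F_0}{F_0}\leq\beta\leq\alpha^{100}\leq\alpha^2/2$. Hence $\ip{\nu F_1}{F_1}\geq\alpha^2/2$ by \eqref{eq:split}. As $\|F_1\|\leq1$, we get $\phi(F_1)\leq2\phi+\log2\leq40\phi$.

Now suppose that $\phi<1/40$. We show that $w(P)\leq9/10$ for every class $P$. If instead $w(P)>9/10$ and $gP\neq P$, then $gf$ has norm less than $10^{-1/2}$ on $P$, and $f$ has norm less than $10^{-1/2}$ off $P$. Thus $\ip{gf}f<2/3$. By \eqref{eq:classes}, it follows that
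\[
\phi\geq1-\alpha\geq(1-\beta)/3>0.
\]
But $1-\beta\geq1-e^{-100\phi}\geq30\phi$ in this range of $\phi$, a contradiction. Therefore $\|F_0\|^2=\sum_Pw(P)^2\leq9/10$, and $\|F_1\|^2\geq1/10$. We also have $\D(F_1)\leq\D(F)\leq1-\alpha^2\leq2\phi$. Hence
\[
e^{-\phi(F_1)}\geq1-20\phi\geq e^{-40\phi},
\]
which proves the claim.

Both $\ip{\nu F_1}{F_1}$ and $\|F_1\|^2$ are sums over the orbits of $G$ on $X\times X$. So the restriction $f'$ of $F_1$ to some orbit $X'$ is non-zero and has $\phi(f')\leq\phi(F_1)$. Clearly $z(f')\leq2z(f)$. For $(x,y)\in X'$, the groups $\stab(x)$ and $\stab(y)$ are distinct and have the same order, which gives (1).
\end{proof}

\begin{prop}[Transfer to the regular action]\label{prop:transfer}
There is $c_0>0$ such that the following holds. Let $X$ be a transitive $G$-set with $|X|>1$, and let $f\geq0$ be non-zero on $X$, with $\phi(f)\leq c_0b$. Then for all $n\geq1$,
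\[
h(n)\ll z(f)+n\phi(f).
\]
\end{prop}
\begin{proof}
Let $m$ be as in Fact~\ref{fact:base}, and put $c_0=40^{-m}/100$. Choose a maximal subgroup $M$ containing a point stabilizer. By Lemma~\ref{lem:push}, we may replace $X$ by the primitive $G$-set $X_0=G/M$, and $f$ by a function $f_0$ on $X_0$.

Given $X_i$ and $f_i$, stop if $i=m$ or if the action on $X_i$ is free. Otherwise apply Lemma~\ref{lem:squaring} to obtain $X_{i+1}\subseteq X_i\times X_i$ and $f_{i+1}$. The lemma applies because, by induction,
\[
z(f_i)\leq2^iz(f),\qquad\phi(f_i)\leq40^i\phi(f)\leq b/100.
\]

A point of $X_i$ is a tuple of $2^i$ points of $X_0$. Its initial segments of lengths $1,2,4,\dots,2^i$ lie in $X_0,X_1,\dots,X_i$, so their point-wise stabilizers strictly decrease. Retaining only those entries at which the stabilizer drops gives a sequence as in Fact~\ref{fact:base} of length at least $i+1$. Hence $i<m$.

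The process thus stops at a free orbit, which is isomorphic to $G$ acting on itself. Lemma~\ref{lem:return} now gives $h(n)\leq2^mz(f)+40^mn\phi(f)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:subgroups}}

Let $B=-\log\nu^{2n}(H)$, and take $f$ from Lemma~\ref{lem:nash}. Either $B>c_0nb$, or $\phi(f)\leq c_0b$. In the second case Proposition~\ref{prop:transfer} gives $h(2n)\ll B+1$. In both cases,
\[
B\geq c\min\{h(2n),nb\}-C.
\]
By \eqref{eq:square} we have $\nu^n(gH)\leq e^{-B/2}$, and the theorem follows.\qed

\section{Expansion from returns}\label{sec:growth}

\subsection{Preliminaries}

The first result says that $h$ grows at least like a power of $n$, until the walk is nearly uniform.

\begin{prop}[Growth]\label{prop:growth}
There are $\gamma\in(0,1)$ and $a_0\geq1$ such that the following holds. If $a\geq a_0$, $h(n)\geq a$ and $nb\geq a$, then for all integers $j\geq0$,
\[
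h(2^{j+1}n)\geq\min\{2^{\gamma j}a,\ (1-\kappa/2)\log|G|\}.
\]
\end{prop}
\begin{proof}
We first show that for all $t\geq1$,
\begin{equation}\label{eq:flatten}
h(4t)\geq h(2t)+c_1\min\{h(2t),\,tb,\,\log|G|-h(2t)\}-C_1,
\end{equation}
for suitable constants $c_1\leq1\leq C_1$. Apply Fact~\ref{fact:bsg} with
\[
\rho=\nu^t,\qquad K=2e^{(h(4t)-h(2t))/2}.
\]
The hypothesis holds because $\|\nu^t\|_2^2=e^{-h(2t)}$ and $\|\nu^{2t}\|_2^2=e^{-h(4t)}$. By Fact~\ref{fact:product}, the resulting set $A$ lies in a proper subgroup, or has $|A|\leq K^C$, or has $A^3=G$.

In the first two cases, $\nu^t$ gives mass at least $K^{-C}$ to a coset of a proper subgroup; in the second case this subgroup is trivial. Theorem~\ref{thm:subgroups} then gives $\log K\geq c\min\{h(2t),tb\}-C$. In the third case, $|G|\leq K^Ce^{h(2t)}$. This proves \eqref{eq:flatten}.

Define $\gamma$ by $2^\gamma=1+c_1\kappa/4$, and put $a_0=4C_1/(c_1\kappa)$. We induct on $j$, the case $j=0$ being clear. Let $t=2^jn$ and $u=2^{\gamma j}a$. If $h(2t)\geq(1-\kappa/2)\log|G|$, the next case follows by monotonicity. Otherwise,
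\[
h(2t)\geq u,\qquad tb\geq u,\qquad\log|G|-h(2t)\geq\tfrac\kappa2\log|G|\geq\tfrac\kappa2u.
\]
Then \eqref{eq:flatten} gives $h(4t)\geq u+c_1\kappa u/2-C_1\geq2^\gamma u$.
\end{proof}

The second result is needed only to treat bounded values of $a$.

\begin{lem}\label{lem:rigid}
If $f\colon G\to\mathbb R$ takes at most $K$ values and $\max f-\min f\geq\theta>0$, then $\D(f)\geq\frac12(1-\beta)(\theta/K)^2$.
\end{lem}
\begin{proof}
Two consecutive values of $f$ differ by at least $\theta/K$. Let $Y$ be the set on which $f$ is at least the larger of the two. If $gY\neq Y$, then $\|gf-f\|^2\geq(\theta/K)^2$. The set-wise stabilizer of $Y$ is a proper subgroup, so the claim follows from \eqref{eq:coset}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The hypotheses say that $h(n)\geq a$ and $nb\geq a$. In particular $a\leq\log|G|$. Put $C_2=1/\gamma-1$.

\begin{proof}[Proof when $a\geq a_0$]
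Let $j\geq0$ be least with $2^{\gamma j}a\geq\log|G|$, and let $N=2^{j+1}n$. Then
\[
N\leq4n(\log|G|/a)^{1/\gamma},
\]
and Proposition~\ref{prop:growth} gives $|G|\nu^N(1)\leq|G|^{\kappa/2}$. On the other hand, each $\pi(\nu)$ is positive semi-definite, so Fact~\ref{fact:char} gives
\[
|G|\nu^N(1)=\sum_\pi\dim(\pi)\tr\bigl(\pi(\nu)^N\bigr)\geq|G|^\kappa\|\mu\|^{2N}.
\]
Therefore
\[
-\log\|\mu\|\geq\frac{\kappa\log|G|}{4N}\geq\frac\kappa{16}\cdot\frac an\left(\frac a{\log|G|}\right)^{C_2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof when $a<a_0$]
In this case $a/n\leq\min\{b,a_0\}$. So it suffices to show that every $\mu$ satisfies
\begin{equation}\label{eq:uncond}
-\log\|\mu\|\gg\min\{b,1\}(\log|G|)^{-C_2}.
\end{equation}
Note that $1-\beta\geq\frac12\min\{b,1\}$, and put $K_0=e^{2a_0+2}$.

If $|G|\leq K_0$, let $f$ be a real unit eigenfunction of $\nu$ on $G$ with mean zero and eigenvalue $\|\mu\|^2$. Then $\max f-\min f\geq|G|^{-1/2}$. Lemma~\ref{lem:rigid} gives $1-\|\mu\|^2\gg1-\beta$, which implies \eqref{eq:uncond}.

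If $|G|>K_0$, let $t=\lceil D/\min\{b,1\}\rceil$, where $D\geq a_0$ is a large constant. Suppose that $h(2t)<a_0$. Lemma~\ref{lem:nash}, with $H$ trivial, gives a unit vector $f\geq0$ on $G$ such that $|\supp f|\leq K_0$ and $\D(f)\leq\phi(f)\leq a_0/t$. This function takes at most $K_0+1$ values, its minimum is $0$, and its maximum is at least $K_0^{-1/2}$. Lemma~\ref{lem:rigid} gives $1-\beta\ll\min\{b,1\}/D$, which is false for large $D$.

Thus $h(2t)\geq a_0$, and also $2tb\geq a_0$. The case already proved, with $2t$ in place of $n$ and $a_0$ in place of $a$, yields \eqref{eq:uncond}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Cayley graphs of large girth}

Let $S$ be a symmetric generating set of $G$. If $S\subseteq gH$, then $H$ contains all words of even length in $S$. These form a subgroup of index at most two, so $H=G$. Consequently
\begin{equation}\label{eq:generate}
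\beta(\mu_S)\leq1-1/|S|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
Take $\mu=\mu_S$, so that $\nu=\mu*\mu$. Let $k=\lceil\ell/2\rceil-1$. Then $k\geq\ell/4$ and $2k<\ell$. Closed walks of length $2k$ in the Cayley graph therefore correspond to closed walks in the $d$-regular tree. Kesten's bound \cite{Kesten} gives
\[
\nu^k(1)\leq\left(\frac{2\sqrt{d-1}}d\right)^{2k}\leq(8/9)^k\leq e^{-k/9}.
\]
Put $n=dk$ and $a=k/9$. Then $\nu^n(1)\leq e^{-a}$, and $\beta^n\leq e^{-k}$ by \eqref{eq:generate}. Theorem~\ref{thm:main} gives
\[
-\log\|\mu\|\geq\frac cd\left(\frac\ell{\log|G|}\right)^C.
\]
The right side is $O(1)$, since $a\leq\log|G|$. So the same bound holds for $1-\|\mu\|$ after decreasing $c$.
\end{proof}

\subsection{A single representation}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $\sigma=-\log\max\{\|\pi(\mu)\|,\beta\}$, so that $0\leq\sigma\leq b\leq\log|G|$. We must show that $-\log\|\mu\|\gg\sigma$. We may assume that $\sigma>0$. By \eqref{eq:uncond}, we may also assume that $|G|$ is large.

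Let $\chi$ be the character of $\pi$. By Fact~\ref{fact:char},
\[
\|\pi(\mu)\|^{2n}\geq\frac{\tr(\pi(\nu)^n)}{\chi(1)}=\sum_g\nu^n(g)\frac{\chi(g)}{\chi(1)}\geq\nu^n(1)-C|G|^{-\kappa}.
\]
Take $n=\lceil\log|G|/\sigma\rceil$. Then $\nu^n(1)\leq|G|^{-\kappa/2}$ and $\beta^n\leq|G|^{-1}$. Theorem~\ref{thm:main}, with $a=\frac\kappa2\log|G|$, gives $-\log\|\mu\|\gg a/n\gg\sigma$.

This proves the first assertion. It also proves the lower bound for the gap, since $1-x^c\geq c(1-x)$ for $x,c\in[0,1]$.

For the upper bound, $\|\mu\|\geq\|\pi(\mu)\|$ by definition. Choose a proper subgroup $H$ with a coset of $\mu$-measure $\beta$. Splitting off the constant functions on $G/H$ gives
\[
\beta^2\leq\nu(H)\leq\frac1{[G:H]}+\left(1-\frac1{[G:H]}\right)\|\mu\|^2.
\]
Since $[G:H]\geq2$, we get $1-\|\mu\|\leq1-\|\mu\|^2\leq4(1-\beta)$.
\end{proof}

\subsection{Symmetry sets}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
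Since $\nu(1)\leq\beta$, part (1) is Theorem~\ref{thm:main} with $n=1$ and $a=\epsilon\log|G|$.

For part (2), put $\sigma=\log(2/\alpha)\geq\log2$ and $z=\log|Y|$. Suppose for a contradiction that
\[
b>DJ^D\sigma+z/J,
\]
where $D$ is a large constant. The implied constants below do not depend on $D$.

The function $f=1_Y$ satisfies $\ip{\mu f}f\geq\alpha\|f\|^2$. Hence $\|\mu f\|\geq\alpha\|f\|$, and $\phi(f)\leq2\sigma\leq c_0b$. Choose $j$ with $2^j\leq b/\sigma<2^{j+1}$. Proposition~\ref{prop:transfer} gives
\[
h(2^{j+1})\ll z+2^j\sigma\ll Jb.
\]
Proposition~\ref{prop:growth}, with $n=1$ and $a=b$, gives
\[
h(2^{j+1})\geq\min\{(DJ^D/2)^\gamma b,\ \tfrac12\log|G|\}.
\]
For large $D$, the first term in the minimum exceeds the upper bound. Therefore $\log|G|\ll Jb$.

Theorem~\ref{thm:main}, with $n=1$ and $a=b$, now gives $-\log\|\mu\|\gg bJ^{-C}$. For large $D$ this forces $\|\mu\|<\alpha/2$. Splitting off the constant functions on $X$, we obtain
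\[
\alpha|Y|\leq\ip{\mu f}f\leq\frac{|Y|^2}{|X|}+\|\mu\||Y|<\alpha|Y|,
\]
a contradiction.
\end{proof}

\subsection{Linear fractional transformations}

The following is Bourgain's incidence theorem \cite{Bourgain} with a polynomial exponent. The proofs in \cite{Bourgain,Murphy,JZ} give a value of $\delta$ that is exponentially small in $u/\epsilon$.

\begin{cor}
Let $p\geq5$ be prime, $0<\epsilon\leq1$ and $u\geq1$. Let $Y\subseteq\F_p$ and $S\subseteq SL_2(\F_p)$ be non-empty, with $|Y|\leq p^{1-\epsilon}$ and $|Y|\leq|S|^u$. Suppose that $|S\cap gH|\leq|S|^{1-\epsilon}$ for all cosets $gH$ of proper subgroups. Then
\[
|\{(x,y,g)\in Y\times Y\times S\colon gx=y\}|\leq2|Y|^{1-\delta}|S|,\qquad\delta=c(\epsilon/u)^C,
\]
where $c$ and $C$ are absolute constants.
\end{cor}
\begin{proof}
Write the left side as $\alpha|Y||S|$. Let $\mu$ be the image of $\mu_S$ in $PSL_2(\F_p)$, acting on the projective line. Then $\beta(\mu)\leq|S|^{-\epsilon}$. If $\alpha<2|Y|/(p+1)$, then $\alpha<2|Y|^{-\epsilon}$. Otherwise, Theorem~\ref{thm:poly}(2) with $J=2u/\epsilon$ gives
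\[
(\alpha/2)^{CJ^C}\leq|S|^{-\epsilon/2}\leq|Y|^{-1/J}.\qedhere
\]
\end{proof}

\subsection{Groups of integer matrices}

Finally, the gap in super-strong approximation at prime moduli is polynomial in the \emph{logarithm} of the size of the generators. For free subgroups of $SL_2(\Z)$, the bound of \cite{Kowalski} is exponential in this logarithm.

\begin{cor}
Let $S\subseteq SL_N(\Z)$ be a finite symmetric set that generates a Zariski dense subgroup, where $N\geq2$. Suppose that its elements have operator norm at most $R$, with $R\geq2$. Let $p\geq5$ be any prime such that $S$ generates $G=PSL_N(\F_p)$, and let $\mu$ be the image of $\mu_S$ in $G$. Then
\[
1-\|\mu\|\geq c\,(|S|\log R)^{-C},
\]
where $c$ and $C$ depend only on $N$.
\end{cor}
\begin{proof}
The argument for \eqref{eq:generate} gives $\beta(\mu)\leq1-1/|S|$. It also shows that $S$ lies in no coset of a virtually solvable subgroup of $GL_N(\mathbb R)$. Under this condition, \cite[Theorem 1.4]{BB1} states that a product of $t$ independent uniform elements of $S$ takes any given value with probability at most $e^{-c_2t/|S|}$. Here $c_2\in(0,1]$ depends only on $N$.

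Let $n=\lfloor\log(p/2)/(2\log R)\rfloor$ and $a=c_2n/|S|$. If $a<1$, then $\log p\ll|S|\log R$, and the claim follows from \eqref{eq:uncond}.

Suppose that $a\geq1$. A product of $2n$ elements of $S$ has entries smaller than $p/2$ in absolute value. So if it is scalar modulo $p$, it equals $\pm I$. Hence $\nu^n(1)\leq2e^{-2a}\leq e^{-a}$, and also $\beta^n\leq e^{-a}$. Since $a/n\gg1/|S|$ and $a/\log|G|\gg1/(|S|\log R)$, Theorem~\ref{thm:main} completes the proof.
\end{proof}

\end{document}
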